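# The n-body problem has no new real-analytic first integral, for any masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ and every choice of positive masses, each real-analytic or real-meromorphic first integral of the planar or spatial Newtonian $n$-body problem, in the centre-of-mass frame, is functionally dependent on the energy and the angular momentum. The proof uses orbits on which three bodies pass close to a triple collision. The obstruction is a residue at infinity in the second variational equation, which we compute in closed form by Combot's method.

## 1. Statement and context

Let $\mathcal M$ be the real phase space of the $n$-body problem in $\mathbb R^d$, with the centre of mass fixed at the origin and collisions removed. Let $H$ be the energy and $L$ the angular momentum. Write $dL$ for the exterior product of the differentials of the components of $L$. Each level $\mathcal M_E=\{H=E\}$ is a connected analytic manifold. A function is *real-meromorphic* if it is locally a quotient of real-analytic functions.

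**Theorem 1.** *Let $n\ge3$ and $d\in\{2,3\}$, and fix arbitrary masses $m_1,\dots,m_n>0$.*

1. *Let $E\in\mathbb R$, with $E\ne0$ if $n=3$. Every real-meromorphic first integral $F$ on $\mathcal M_E$ satisfies $dF\wedge dL\equiv0$.*
2. *Every real-meromorphic first integral $F$ on $\mathcal M$ satisfies $dF\wedge dH\wedge dL\equiv0$.*

Part 2 follows from part 1, applied to almost every level. In particular, the problem is never Liouville integrable with real-analytic integrals. Analyticity matters, because smooth extra integrals exist in the scattering region [4].

### Previous results

- Bruns [1], completed by Julliard-Tosel [6], excluded new *algebraic* integrals. Poincaré [11] excluded new analytic integrals that also depend analytically on a *small mass parameter*. His theorem does not apply to fixed masses.
- Tsygvintsev [13] and Morales-Ruiz and Simon [10] excluded an additional *complex-meromorphic* integral of the planar three-body problem, the former with three exceptional families of masses. The paper [10] also bounds the number of additional integrals for $n=4,5,6$ equal masses.
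- For all $n$ and all masses, Combot [3] excluded *complete* complex-meromorphic integrability in the plane. Maciejewski, Przybylska and Combot [8] excluded complete rational integrability on each planar level $(H,L)\ne(0,0)$.
- In the real domain, Shibayama [12] excluded real-meromorphic integrals of the isosceles three-body problem for a range of masses. Symbolic dynamics is known in the planar three-body problem for an open set of masses [9], and whenever the masses are not all equal [5].

The complex-meromorphic results require the integral to extend along a whole complex orbit, which a real-analytic function need not do. For general $n$, they also leave room for some additional integrals. Theorem 1 removes both restrictions and includes the spatial problem. To my knowledge, for general $n$ and arbitrary masses it is new even for complex-meromorphic integrals. We do not treat integrals defined only on a single level of $L$, which is the setting of [8].

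### Method

Combot [2] studies the second variational equation of potentials of degree $-1$ using figure-eight loops. He reduces the obstruction to a residue at infinity of products of Legendre-type functions, and evaluates it for all eigenvalues by recurrences. We apply this idea to a three-body cluster inside the $n$-body system.

1. We construct orbits that pass near a triple collision and are holomorphic in a regularised time (§4).
2. Continuing them around the collision orbit shows that a *real* integral is invariant under the holonomy of two *complex* figure-eight loops (§5).
3. Such an integral Poisson-commutes with the eigenvalues of the holonomy. The residue computation (§3) shows that these eigenvalues detect the tidal field of the other bodies.
4. The tidal field determines the motion of those bodies (§7), so only the rotational symmetry can remain.

The use of lowest-order terms along an invariant manifold is due to Ziglin [14]. He also drew real-analytic conclusions from complex monodromy in other problems [15].

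We write formulas for $d=3$; for $d=2$, delete the third component. Dot products and $|\cdot|^2$ are extended complex-bilinearly, and $S[x]=x\cdot Sx$.

## 2. Choice of the cluster

For three bodies at positions $\alpha_i$ on a line, consider the operator
$$v\mapsto\Big(\sum_{j\ne i}m_j\frac{v_i-v_j}{|\alpha_i-\alpha_j|^3}\Big)_i$$
on $\mathbb R^3$ modulo constants. It is symmetric for the mass inner product. The configuration is an Euler central configuration when $\alpha$ is an eigenvector. Let $\mu$ be the other eigenvalue divided by that of $\alpha$.

The polynomial
$$\Pi(\mu)=36576\mu^4+237847\mu^3+309292\mu^2-665795\mu-1277640$$
has exactly one positive root $\mu_*$, by Descartes' rule. It satisfies $1.7<\mu_*<1.75$.

**Lemma 2.** *Some three of the bodies have an Euler configuration with $1<\mu\le12/5$. If $n\ge4$, we can also require $\mu\neq\mu_*$.*

*Proof.* Take masses $a,1,b$ in this order, with $a,b\le1$, and gaps $1/y,1/z$ of sum $1$. Put $\phi(y)=y^2+y+1$. In terms of the difference quotients across the two gaps, the operator is
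$$\begin{pmatrix}(1+a)y^3+b&-b\phi(z)\\-a\phi(y)&(1+b)z^3+a\end{pmatrix}.$$
The configuration is central when the row sums agree, that is, when
$$\Gamma:=y^3+ay\phi(y)-z^3-bz\phi(z)=0.$$
The common row sum is then $a+b+y^2+z^2$. So $e=\mu-1>0$ is determined by
$$\Phi:=a(\phi(y)-e)+b(\phi(z)-e)-e(y^2+z^2)=0.$$
At $e=7/5$ we have $\Phi\le-\frac15(y+z-1)(y+z-4)\le0$, since $y+z\ge4$. Hence $\mu\le12/5$, with equality for equal masses.

Let $\partial=y^2\partial_y-z^2\partial_z$, which preserves the constraint on the gaps. Then
$$\partial\Gamma\ge3y^4+3z^4+a(3y^4+2y^3)>0.$$
So the configuration is unique and depends smoothly on $(a,b)$. The derivative of $e$ in $a$ has the sign of $(\phi(y)-e)\,\partial\Gamma-y\phi(y)\,\partial\Phi$. This is positive when $e\le3/4$, because then
$$\phi(y)-e>\tfrac34\phi(y),\qquad y\,\partial\Phi\le a(2y^4+y^3)+\tfrac32yz^3\le\tfrac34\partial\Gamma .$$
The same holds for $b$. Thus a segment along which $a$ and $b$ are nondecreasing contains at most one point with $\mu=\mu_*$.

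Now let $m_1\ge m_2\ge m_3\ge m_4$. If $m_2=m_3=m_4$, use these three bodies. Otherwise the pairs $(m_3,m_4)/m_1$ and $(m_2,m_3)/m_1$ are distinct, and one of them has $\mu\ne\mu_*$. ∎

Number the chosen bodies $1,2,3$. Let $\alpha,\beta$ be the two mass-orthonormal eigenvectors with centre of mass zero. Write the positions of the three bodies relative to their centre of mass as $\alpha_ix+\beta_iw$, with $x,w\in\mathbb R^d$.

Let $y_j$, for $j\ge4$, be the other positions relative to that centre. Let $Y=(y,p_y)$ be the state of the *outer problem*, in which the cluster is replaced by a point mass. Then
$$H=\tfrac12(|\dot x|^2+|\dot w|^2)-U_3(x,w)+H_{\rm out}(Y)-W(x,w,y),$$
where $U_3$ is the force function of the cluster and
$$W=\tfrac12\mathcal T[x]+\tfrac12\mathcal T[w]+O(|(x,w)|^3),\qquad \mathcal T(y)=G\sum_{j\ge4}m_j\frac{3y_jy_j^{\top}-|y_j|^2\,\mathrm{Id}}{|y_j|^5}.$$
Put $h(Y)=E-H_{\rm out}(Y)$. If $n=3$, then $Y$ is absent, $W=0$ and $h=E$.

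Choose the unit of time so that $U_3(x,0)=2/|x|$. The function $U(X)=U_3(e_1,X)$ is symmetric about the $e_1$-axis. It satisfies
$$\nabla U(0)=0,\qquad 2+\nabla^2U(0)=\operatorname{diag}(A,B,B),\qquad A=2+4\mu,\quad B=2-2\mu .$$
Moreover $\nabla U=U_1e_1+U_2X$, with analytic scalar functions satisfying $U_1(0)=0$ and $U_2(0)=-2\mu$. Since $6<A<12$ and $B<0$,
$$A,B\notin\{j(j+1):j\in\mathbb Z\}.\tag{2.1}$$

## 3. The linear model and its residues

For a small constant symmetric matrix $S$, consider
$$\ddot x=-\frac{2x}{r^3}+Sx,\qquad \ddot w=2\mu\,\nabla^2\Big(\frac1{|x|}\Big)w+Sw,\qquad r=|x|.\tag{3.1}$$
Take $x(0)=e_1$ and $\dot x(0)$ a multiple of $e_2$ close to $2e_2$. The energy $e=\frac12|\dot x|^2-2/r-\frac12S[x]$ is then small.

In the time $s$ given by $dt=r\,ds$, the functions $x$ and $r$ are holomorphic on $|s|\le3$, by the Kustaanheimo–Stiefel regularisation [7]. Primes on functions of $s$ denote $d/ds$. For $(e,S)=0$ the orbit is the parabola
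$$x=(1-s^2)e_1+2se_2,\qquad r=1+s^2.$$

Let $\gamma_\pm$ be the standard positive loops from $0$ around $\pm i$. Define the figure-eight loops
$$\gamma_1=\gamma_+^{-1}\gamma_-,\qquad\gamma_2=\gamma_-\gamma_+^{-1}.$$
Let $M_1(e,S)$ and $M_2(e,S)$ be the corresponding monodromy matrices of the $w$-equation.

Suppose $S_{13}=S_{23}=0$, so that $x$ is planar. Put $x^\perp=e_3\times x$, $C=x^\perp\cdot\dot x$ and $w=\xi x+\eta x^\perp+X_3re_3$. Substitution shows that $(\xi,\eta)$ solves the Euler–Lagrange equations of
$$\mathcal Q=r(\xi'^2+\eta'^2)-4C\eta\xi'+A\xi^2+\big(B+rS[x^\perp]-rS[x]\big)\eta^2.\tag{3.2}$$
The coefficients satisfy
$$r''=2+2er+2rS[x],\qquad C'=r\,x^\perp\!\cdot Sx,\qquad r'^2+C^2=4r+r^2(2e+S[x]).\tag{3.3}$$
For $S=0$, the Lagrangian of $X_3$ is $rX_3'^2+(B-C^2/r)X_3^2$.

The splitting of such equations into two-dimensional blocks is known [8, 13]. We need an explicit form of it.

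**Lemma 3.** *At $(e,S)=0$, the solution space is a symplectically orthogonal sum of monodromy-invariant planes $V_1,\dots,V_d$, with $V_3\cong V_2$. On $V_j$, the matrix $M_1$ has eigenvalues $\Lambda_j^{\pm1}$, with $\Lambda_j>1$ and $\Lambda_1\ne\Lambda_2$. The group $\langle M_1,M_2\rangle$ is Zariski dense in $SL(V_1)\times SL(V_2)$.*

*Proof.* The equations are
$$(r\xi')'-4\eta'=A\xi,\qquad(r\eta')'+4\xi'=B\eta,\qquad(rX_3')'=(B-4/r)X_3.\tag{3.4}$$
For a solution $P$ of the Legendre equation $(rP')'=\lambda P$, put
$$Q=-3\nu(\nu+1)P+4\nu sP'+(1-s^2)P'',\qquad N=2\nu P'-2sP''.$$
Differentiating the Legendre equation twice, one checks that
$$(rQ')'-4N'=\lambda Q,\qquad(rN')'+4Q'=(\lambda-6\nu)N.$$
This gives three spaces of solutions:

- $V_1$: $(\xi,\eta)=(Q,N)$, with $\lambda=A$ and $\nu=\mu$.
- $V_2$: $(\xi,\eta)=(-N,Q)$, with $\lambda=B$ and $\nu=-\mu$.
- $V_3$: $X_3=rP''$, with $\lambda=B$.

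The Legendre equation has exponents $0,0$ at $\pm i$. Its exponents in $s$ at infinity are $p$ and $-1-p$, where $p(p+1)=\lambda$. So $\gamma_\pm$ act as nontrivial unipotents, and their product has trace
$$T(\lambda)=2\cos2\pi p=-2\cos\big(\pi\sqrt{1+4\lambda}\big).$$
By (2.1), $\kappa=T(\lambda)-2$ is negative for $\lambda=A,B$. In a suitable basis,
$$\gamma_+=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad\gamma_-=\begin{pmatrix}1&0\\\kappa&1\end{pmatrix},\quad\{\gamma_1,\gamma_2\}=\left\{\begin{pmatrix}1-\kappa&-1\\\kappa&1\end{pmatrix},\begin{pmatrix}1&-1\\\kappa&1-\kappa\end{pmatrix}\right\}.$$
The last two matrices have no common eigenvector, and both have trace $2-\kappa>2$. A proper irreducible algebraic subgroup of $SL_2$ is finite or normalises a torus, and in the latter case its elements outside the torus have trace zero. So the two matrices generate a Zariski dense subgroup. By irreducibility, the three nonzero maps from $P$ to solutions of (3.4) are injective.

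Next, $T(A)\ne T(B)$. For $\mu>9/8$ we have $T(B)<-2\le T(A)$. For $\mu\le9/8$, the larger exponents satisfy
$$0<p_A-2<\tfrac45(\mu-1)<2(\mu-1)<-p_B\le\tfrac12 .$$
Thus $\Lambda_1\neq\Lambda_2$, which gives the orthogonal direct sum. If the closure of the group were not the full product, Goursat's lemma would make the traces on $V_1$ and $V_2$ equal up to sign. They are positive and distinct. ∎

For $S=0$, the matrix $M_1(e,0)$ has a planar and a vertical block, each with simple eigenvalues. So it has a holomorphic eigenbasis, with eigenvalues $\Lambda_j(e)^{\pm1}$. In this basis, the diagonal entry of $M_1(e,S)$ corresponding to $\Lambda_j$ is
$$\Lambda_j(e)+l_j(S)+O(|e||S|+|S|^2),\qquad l_j\text{ linear}.\tag{3.5}$$
The first derivatives in (3.5) are governed by the second variational equation along the parabola.

**Proposition 4.**

1. *$\Lambda_2'(0)\ne0$. If $d=3$, also $\Lambda_2'(0)\ne\Lambda_3'(0)$.*
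2. *If $\mu\ne\mu_*$, then $l:=l_1-\dfrac{\Lambda_1'(0)}{\Lambda_2'(0)}\,l_2$ has the form*
$$l(S)=l^0(S_{11}+S_{22})+2l^1(S_{11}-S_{22}),\qquad l^1\ne0 .$$

*Proof.* The forms $l_1,l_2$ do not involve $S_{13},S_{23}$, by reflection in the plane. They do not involve $S_{33}$, which is absent from the planar equations. The symmetry $(s,x_2)\mapsto(-s,-x_2)$ reverses the sign of $S_{12}$ and inverts $\gamma_1$. It therefore preserves the spectrum, and $S_{12}$ is absent too. It remains to differentiate in $e$ and in the direction $S_*=\operatorname{diag}(2,-2,0)$.

*Reduction to a residue.* Assume first that $2p\notin\mathbb Z$, that is, $\mu\ne9/8,\ 27/16$. Take the Legendre solutions $s^p(1+O(s^{-2}))$ and $s^{-1-p}(1+O(s^{-2}))$. For an expression $f$ quadratic in the solution, polarise $f$ on this pair. The result is a Laurent series at infinity; let $\langle f\rangle$ be its coefficient of $s^{-1}$. Then $\langle f'\rangle=0$.

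Under a variation $\delta\mathcal Q$, the monodromy $M$ of a loop changes by $\delta M=MK$. Up to a universal constant, $K$ is the Hamiltonian matrix of the quadratic form $\oint\delta\mathcal Q\,ds$ on solutions. The diagonal blocks give a first-order deformation of the representation in each $SL(V_j)$.

For the unipotents $\gamma_\pm$, the variation of the trace is a multiple of $\oint\delta\mathcal Q\,ds$ evaluated on the fixed solution. That solution is holomorphic at $\pm i$. We shall see that $\delta\mathcal Q$ has polynomial coefficients modulo derivatives, so this variation vanishes. The identity $\operatorname{tr}\gamma_1+\operatorname{tr}\gamma_+\gamma_-=\operatorname{tr}\gamma_+\operatorname{tr}\gamma_-$ then gives $\delta\operatorname{tr}\gamma_1=-\delta\operatorname{tr}\gamma_+\gamma_-$.

The loop $\gamma_+\gamma_-$ is diagonal on the chosen pair, so the variation of its trace is a fixed multiple of $\langle\delta\mathcal Q\rangle$. The multiple is found by varying the constant $A$ or $B$, for which the trace is exactly $T(\lambda)$. Hence
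$$\delta\operatorname{tr}(\gamma_1|V_j)=-T'(\lambda)\,\frac{\langle\delta\mathcal Q\rangle}{\langle Q^2\rangle},\tag{3.6}$$
with $X_3^2$ in place of $Q^2$ for $j=3$.

*The two variations.* Rescaling the parabola adds the same constant to $\delta r$ and $\delta C$, and does not change the traces. Modulo this, (3.3) gives $\delta r=r\chi'-r'\chi$, with:

| direction | $\chi$ | $\delta C$ |
|---|---|---|
| $e$ | $\frac16s^3-\frac12s$ | $0$ |
| $S_*$ | $\frac1{70}s^7-\frac{23}{90}s^5-\frac7{18}s^3-\frac{19}6s$ | $\frac43(s^6-3s^2-2)$ |

In the direction $S_*$, the coefficient of $\eta^2$ in (3.2) also changes, by $-4r(1-6s^2+s^4)$.

Put $V=A\xi^2+B\eta^2$. Equations (3.4) imply
$$\big(r(\xi'^2+\eta'^2)-V\big)'=-r'(\xi'^2+\eta'^2),\qquad\big(r(\xi\eta'-\eta\xi')+2\xi^2+2\eta^2\big)'=-6\mu\xi\eta .$$
Multiply the first identity by $\chi$ and the second by $\phi=s^5/5-s^3/3-2s$. Modulo derivatives, we obtain
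$$\delta_e\mathcal Q\equiv\tfrac12(s^2-1)V,\tag{3.7}$$
$$\begin{aligned}\delta_{S_*}\mathcal Q\equiv{}&\big(\tfrac1{10}s^6-\tfrac{23}{18}s^4-\tfrac76s^2-\tfrac{19}6\big)V-\tfrac{16}3(s^4-s^2-2)(\xi^2+\eta^2)\\&+16(s^5-s+\mu\phi)\xi\eta-4(s^6-5s^4-5s^2+1)\eta^2 .\end{aligned}\tag{3.8}$$
For the vertical equation, the same argument gives (3.7) with $V=BX_3^2$.

Let $a_j$ and $b_j$ be the quotient of residues in (3.6), in the directions $e$ and $S_*$ respectively. Put $\Delta=9\mu^2-\mu-2>0$. Inserting the moments from the Appendix gives
$$a_1=-\frac{72\mu(\mu-1)(2\mu+1)(3\mu+1)}{(16\mu+5)\Delta},\quad a_2=\frac{12\mu(\mu-1)(9\mu^2+\mu-4)}{(8\mu-5)\Delta},\quad a_3=\frac{12\mu(\mu-1)}{8\mu-5},$$
$$b_1=-\frac{128\mu(\mu-1)(2\mu+1)(1782\mu^3-4653\mu^2-272\mu+5375)}{(16\mu+5)(16\mu-7)(16\mu-27)\Delta},$$
$$b_2=\frac{32\mu(\mu-1)(891\mu^4+3870\mu^3+3847\mu^2+5692\mu+8200)}{(8\mu-5)(8\mu+7)(8\mu+27)\Delta}.$$
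Therefore
$$a_1b_2-a_2b_1=\frac{-3840\,\mu^2(\mu-1)^2(2\mu+1)\,\Pi(\mu)}{\Delta\,(16\mu+5)(16\mu-7)(16\mu-27)(8\mu-5)(8\mu+7)(8\mu+27)}.$$

The derivatives of the traces are continuous in $\mu$, so the resulting formulas extend to the two excluded values. On $1<\mu\le12/5$ we have $T'(B)\ne0$, $a_2\ne0$ and $a_2\ne a_3$. This proves part 1.

The Jacobian of the two planar traces is $T'(A)T'(B)(a_1b_2-a_2b_1)$. The only zero of $T'(A)$ in our range is a simple one at $\mu=27/16$, and it cancels the pole. So the Jacobian vanishes only at $\mu_*$. This says that $l(S_*)\neq0$ for $\mu\ne\mu_*$, which is part 2. ∎

## 4. A holomorphic family through triple collision

Fix a real collision-free outer state $Y_*$ with $h(Y_*)\ne0$. For $n\ge4$ it will be specified in Lemma 8. The parameters $(\varepsilon,R,Y)$ range over a small connected complex neighbourhood $\mathcal P$ of $\{0\}\times SO(d)\times\{Y_*\}$, which we shrink when needed.

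**Proposition 5.** *There are $s_0>0$ and functions $x,w,r,Y(\cdot)$, holomorphic in $|s|<2s_0$ and in the parameters, with the following properties.*

1. *Where $r\ne0$, they solve the $n$-body problem with energy $E$ and $dt=r\,ds$. We have $r^2=|x|^2$, and the distances within the cluster are $r$ times nonvanishing holomorphic functions.*
2. *For $\varepsilon\neq0$, the function $r$ has exactly two zeros, each within $|\varepsilon|/10$ of one of $\pm i\varepsilon$. For $\varepsilon=0$ it vanishes only at $s=0$.*
3. *At $s=0$ we have $Y(0)=Y$, $x=\varepsilon^2Re_1$ and $\dot x=2\upsilon\varepsilon^{-1}Re_2$, where $\upsilon^2=1+\frac12\varepsilon^2h+O(\varepsilon^6)$ and $\upsilon\approx1$. Also $(\varepsilon^{-2}w,\varepsilon\dot w)=O(\varepsilon^8)$.*
4. *The family is equivariant under rotations, and is real for real $s$ and real parameters.*

*Proof.* **Step 1: regularisation.** Identify $\mathbb R^3$ with the imaginary quaternions, and complexify. Put
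$$x=ue_1\bar u,\qquad w=uX\bar u,\qquad r=\bar uu,\qquad\bar uu'=\tfrac12r'+k,$$
where $X$ and $k$ are imaginary. Then $r'^2+4|k|^2=4r|u'|^2$, and
$$\frac{|w'|^2}{2r}=2|u'|^2|X|^2+X'\cdot(r'X+2k\times X)+\frac r2|X'|^2-\frac{2(k\cdot X)^2}r .$$
Put $\mathcal V=h(Y)+W$. Newton's equations at energy $E$ are equivalent to three conditions:

- the Euler–Lagrange equations of $\mathcal L=(|x'|^2+|w'|^2)/2r+U(X)+r\mathcal V$;
- the equation $Y'=r\mathcal Y$, where $\mathcal Y$ is the Hamiltonian field of $-\mathcal V$ in $Y$;
- the vanishing of the conserved energy $r(H-E)$ of $\mathcal L$.

We replace $\mathcal L$ by a Lagrangian without denominators:
$$\mathcal L_m=\mathcal K_m+U(X)+r\mathcal V,$$
$$\mathcal K_m=2|u'|^2(1+|X|^2)+X'\cdot(r'X+2k\times X)+\tfrac r2|X'|^2+2rm^2-4m\,k\cdot X .$$
We impose its Euler–Lagrange equations in $(u,X)$, treating $m$ and $Y$ as given functions of $s$. We add $Y'=r\mathcal Y$ and the division identity
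$$k\cdot X=rm+\ell,\qquad\ell=\ell_0+\ell_1s,\tag{4.1}$$
with unknown constants $\ell_0,\ell_1$.

If $\ell=0$, the equations are those of $\mathcal L+2k_1^2/r$, where $k_1=k\cdot e_1$. If also $k_1=0$, the solution solves the equations of $\mathcal L$, because the extra term is quadratic in $k_1$. The $X$-equation reads
$$(rX')'+4k\times X'+2k'\times X+(r''-4|u'|^2)X+4mk=\nabla U(X)+r\nabla_X\mathcal V.\tag{4.2}$$

Let $u_*$ be a unit quaternion representing $R$. With one more unknown $\upsilon$, we impose at $s=0$
$$u=\varepsilon u_*,\qquad u'=\upsilon u_*e_3,\qquad Y(0)=Y,\qquad\mathcal K_m=U+r\mathcal V .$$
No initial condition is imposed on $X$. For $d=2$, take $u\in\operatorname{span}(1,e_3)$, $X\in\operatorname{span}(e_1,e_2)$ and $m=\ell=0$.

**Step 2: existence.** Rescale $s,u,\varepsilon$ by a factor $\rho$. The system keeps its form, except that $\mathcal V$ and $\mathcal Y$ are multiplied by $\rho^2$ and $\rho^3$, and are evaluated at $(\rho^2x,\rho^2w,Y)$. At $\rho=\varepsilon=0$ it has the solution
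$$u=su_*e_3,\qquad X=0,\qquad m=\ell=0,\qquad\upsilon=1,\qquad Y\text{ constant}.$$

Let $\mathcal A^q$ be the Banach algebra of series $\sum f_js^j$ with $\sum(1+j)^q|f_j|<\infty$. Take $u,X$ in $\mathcal A^2$ and $m,Y$ in $\mathcal A^1$. Read the differential equations in $\mathcal A^0$, and (4.1) in $\mathcal A^1$. This defines a holomorphic map between Banach spaces.

Its linearisation at the solution above consists of the following parts:

- $\delta\upsilon\mapsto4\delta\upsilon$;
- the initial value problems for $\delta u''$ and $\delta Y'$;
- $(\delta m,\delta\ell)\mapsto s^2\delta m+\delta\ell$;
- $\delta X\mapsto(s^2\delta X')'-\operatorname{diag}(A,B,B)\,\delta X$.

The last operator multiplies $s^j$ by $j(j+1)-A$ or $j(j+1)-B$. By (2.1) it is an isomorphism $\mathcal A^2\to\mathcal A^0$. The other parts are clearly invertible.

The implicit function theorem gives a unique nearby solution, holomorphic in the parameters. It is uniform in $R$ by compactness, and uniqueness gives property 4.

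Let $o(1)$ refer to $(\rho,\varepsilon)\to0$. We have $r(0)=\varepsilon^2$, $r'(0)=0$ and $r''=2+o(1)$ on the unit disc. So the zeros of $r$ are $z=\pm i\varepsilon(1+o(1))$, and $r'(z)=2z(1+o(1))$.

**Step 3: $\ell=k_1=0$.** The Lagrangian $\mathcal L_m$ has the symmetry $\delta u=ue_1$, $\delta X=-2e_1\times X$. Its Noether charge is $4(k_1+X_1\ell)$. Since $k_1(0)=0$,
$$k_1(s)=X_1(0)\ell(0)-X_1(s)\ell(s).\tag{4.3}$$

Let $\varepsilon\ne0$, and evaluate at a zero of $r$. There $4|k|^2=-r'^2$ and $(\bar u'u)(\bar uu'')=0$. The imaginary part of the second identity is
$$r'k'-2k\times k'=(r''-2|u'|^2)k.$$
From (4.1) we also have $k\cdot X=\ell$ and $k\cdot X'=r'm+\ell_1-k'\cdot X$ at this point. The dot product of (4.2) with $k$ therefore reduces to
$$r'\ell_1=(2|u'|^2+U_2)\,\ell+U_1k_1 .$$
Using (4.3), the two zeros give
$$\pm2i\varepsilon\ell_1=B(\ell_0\pm i\varepsilon\ell_1)+o(1)\big(|\ell_0|+|\varepsilon\ell_1|\big).$$
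Since $B\ne0,2$, this forces $\ell=0$, and then $k_1=0$. The case $\varepsilon=0$ follows by continuity. Fix a small $\rho>0$ and undo the rescaling. This proves properties 1 and 2.

**Step 4: the estimates.** At $s=\varepsilon=0$, equation (4.2) reads $2\upsilon^2X+\nabla U(X)=0$. Its only small solution is $X=0$, and then $\upsilon=1$.

Put $s=\varepsilon\sigma$, $t=\varepsilon^3\hat t$ and $(x,w)=\varepsilon^2(\hat x,\hat w)$. The scaled solution is holomorphic for $|\sigma|\le3$, including at $\varepsilon=0$. There it is the parabola of §3 rotated by $R$, with $\hat w=0$. Since $Y(\varepsilon\sigma)=Y+O(\varepsilon^3)$, the scaled equations are
$$\frac{d^2}{d\hat t^2}(\hat x,\hat w)=\nabla U_3(\hat x,\hat w)+\varepsilon^6(\mathcal T\hat x,\mathcal T\hat w)+O(\varepsilon^8),\tag{4.4}$$
with $\mathcal T$ frozen at its initial value.

Suppose $\hat w=\varepsilon^jw_j+\cdots$ with $1\le j<8$. Then $R^{-1}w_j$ is a single-valued solution of the $w$-equation in (3.1) at $(e,S)=0$. By Lemma 3 it is zero. So $\hat w=O(\varepsilon^8)$, and the energy relation gives the formula for $\upsilon^2$. ∎

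## 5. Real integrals are invariant under complex holonomy

In the complexified energy level, let $Z$ be the hypersurface $x\cdot\dot x=0$. For $\varepsilon\ne0$, our orbits cross it transversally at $s=0$, because $x\cdot\dot x=r'$ and $r''\neq0$. So $Z$ is symplectic near these points.

It has local coordinates $(\varepsilon,R,Y,\zeta)$, defined by
$$x=\varepsilon^2Re_1,\qquad\dot x\parallel Re_2,\qquad\zeta=(\varepsilon^{-2}R^{-1}w,\ \varepsilon R^{-1}\dot w).$$
Our orbits meet $Z$ in a submanifold $\Sigma$, which is a graph $\zeta=\zeta_0(\varepsilon,R,Y)=O(\varepsilon^8)$. We parametrise $\Sigma$ by $\mathcal P\cap\{\varepsilon\ne0\}$.

By Proposition 5, the loops $\gamma_1,\gamma_2$ in the variable $\sigma=s/\varepsilon$ are closed loops on each of these orbits. Following nearby orbits along them defines germs of return maps $g_1,g_2$ of $Z$. These maps are symplectic, preserve $L$, and **fix $\Sigma$ pointwise**.

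**Proposition 6.** *Let $F$ be a real-meromorphic first integral on $\mathcal M_E$. After shrinking $\mathcal P$, we have $F\circ g_1=F\circ g_2=F$ as germs on $Z$ at every real point of $\Sigma$ with $\varepsilon>0$.*

*Proof.* For $p\in\mathcal P$, let $z_\pm(p)$ be the points of the orbit at $s=\pm s_0$. They depend holomorphically on $p$, including at $\varepsilon=0$. For real $p$ with $\varepsilon=0$, they are real collision-free points. So, after shrinking $\mathcal P$, the function $F$ extends meromorphically to complex neighbourhoods containing all the $z_\pm(p)$.

For $\varepsilon\neq0$, consider paths from $-s_0$ to $s_0$ that avoid the zeros of $r$. Call a path *good* if the flow along it carries the germ of $F$ at $z_-(p)$ to its germ at $z_+(p)$.

For real $p$ with $\varepsilon\ne0$, of either sign, the real segment is good, because $F$ is a real first integral. After clearing denominators, goodness is an identity between holomorphic functions of $p$ and the initial point. By the identity theorem, it persists when $p$ moves in $\mathcal P\cap\{\varepsilon\neq0\}$ and the path is deformed so as to avoid the zeros.

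Start from the real segment at $-\varepsilon<0$. Move the parameter to $\varepsilon$ along the upper or the lower semicircle. The two zeros of $r$ are exchanged by a clockwise or an anticlockwise half-turn, and the segment is dragged into one of two S-shaped paths. These are homotopic to
$$[-s_0,0]\cdot\gamma_+^{-1}\gamma_-\cdot[0,s_0]\qquad\text{and}\qquad[-s_0,0]\cdot\gamma_-\gamma_+^{-1}\cdot[0,s_0].$$
Both are good. Each real half-segment carries $F$ to $F$, so $\gamma_1$ and $\gamma_2$ do as well. ∎

## 6. The normal spectrum

Let $\mathsf M_1,\mathsf M_2$ be the maps induced by $Dg_1,Dg_2$ on the normal space $TZ/T\Sigma$, in the coordinate $\zeta-\zeta_0$.

Modulo $\varepsilon^8$, system (4.4) is the three-body problem in a constant linear field. In that problem $w=0$ is invariant, and the normal equation is (3.1). Also, $\zeta_0$ and its derivatives in $(\log\varepsilon,R,Y)$ are $O(\varepsilon^8)$. Hence $\mathsf M_i$ is holomorphic on $\mathcal P$, and
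$$\mathsf M_i=M_i\big(\varepsilon^2h,\ \varepsilon^6R^{-1}\mathcal TR\big)+O(\varepsilon^8).\tag{6.1}$$

Use the eigenbasis of $M_1(\varepsilon^2h,0)$. The off-diagonal entries of $\mathsf M_1$ are $O(\varepsilon^6)$. By Proposition 4(1) and $h\ne0$, its diagonal entries differ from each other by at least a constant times $|\varepsilon|^2$. So its eigenvalues $\mathsf\Lambda_j^{\pm1}$ are simple for $\varepsilon\ne0$, and its eigenvectors differ from the basis vectors by $O(\varepsilon^4)$. The eigenvalues extend holomorphically to $\varepsilon=0$, with
$$\mathsf\Lambda_j=\Lambda_j(\varepsilon^2h)+\varepsilon^6l_j(R^{-1}\mathcal TR)+O(\varepsilon^8).\tag{6.2}$$

Call a point of $\Sigma$ *generic* if no nonzero homogeneous polynomial of positive degree on the normal space is a common eigenvector of $\mathsf M_1$ and $\mathsf M_2$.

**Lemma 7.** *Generic points are dense among the real points of $\Sigma$.*

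*Proof.* For each degree $q\ge1$, the existence of a common eigenvector defines an analytic subset of $\mathcal P$. By Baire's theorem it suffices to show that this subset is proper.

If it is not, take normalised common eigenvectors $f_\varepsilon$ converging to some $f_0\ne0$ along a sequence $\varepsilon\to0$. By Lemma 3, $f_0$ is an eigenvector of $SL_2\times SL_2$, and hence an invariant. For $d=2$ this is impossible, because the group has an open orbit.

For $d=3$, the invariants on $V_1\oplus V_2\oplus V_2$ are the polynomials in the determinant of the last two vectors. So, in eigencoordinates, $f_0$ is a multiple of $(x_2y_3-y_2x_3)^{q/2}$. Then $f_\varepsilon$ contains both $(x_2y_3)^{q/2}$ and $(y_2x_3)^{q/2}$. These monomials have the eigenvalues $(\mathsf\Lambda_2/\mathsf\Lambda_3)^{\pm q/2}$ under $\mathsf M_1$. They are distinct for small $\varepsilon\ne0$, which is a contradiction. ∎

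Replace $\varepsilon$ by the coordinate $c=\varepsilon\upsilon=\varepsilon+O(\varepsilon^3)$. Define $I_0$ near zero by $\Lambda_2(I_0)=\mathsf\Lambda_2$, and put
$$I=I_0+\tfrac12I_0^2,\qquad J=\mathsf\Lambda_1-\Lambda_1(I_0).$$
These are rotation-invariant functions on $\Sigma$ that depend only on the normal eigenvalues. By (6.2) and Proposition 5(3),
$$I=hc^2+O(c^6),\qquad J=c^6\psi(R,Y)+O(c^8),\qquad\psi=l(R^{-1}\mathcal TR).\tag{6.3}$$

## 7. The spectrum determines the outer motion

On $\Sigma$ we use the frame consisting of $c\,\partial_c$, the left-invariant fields on $SO(d)$, and the $\partial_Y$. In this frame, the Liouville form restricts to
$$p_y\cdot dy+2c\,\vartheta+O(c^{17}),\qquad\vartheta=Re_2\cdot d(Re_1).$$
Let $R_\theta$ be the rotation by $\theta$ in the $(e_1,e_2)$-plane, and let $\partial_\theta$ generate $R\mapsto RR_\theta$. For $d=2$ we have $\vartheta=d\theta$. For $d=3$, $\vartheta$ is a contact form with Reeb field $\partial_\theta$.

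So $\Sigma$ is symplectic, its Poisson tensor is $O(1/c)$, and the Hamiltonian field of $I$ is
$$\mathcal X_I=hc\,\partial_\theta-c^2\mathcal X_{H_{\rm out}}+O(c^5).\tag{7.1}$$

Let $\varphi_t$ be the outer flow, and put
$$\psi_\pm(Y)=\mathcal T[e_1\pm ie_2]=3G\sum_{j\ge4}m_j\frac{(y_{j1}\pm iy_{j2})^2}{|y_j|^5}.$$
For $n\ge4$, Lemma 2 and Proposition 4(2) give
$$\psi(R_\theta,Y)=l^0(\mathcal T_{11}+\mathcal T_{22})+l^1\big(e^{-2i\theta}\psi_++e^{2i\theta}\psi_-\big),\qquad l^1\ne0.\tag{7.2}$$

**Lemma 8.** *Let $n\ge4$. There is a real $Y_*$ with $h(Y_*)\ne0$ and the following property. If $k\in\mathbb C$ and a complex tangent vector $v$ at $Y_*$ satisfy*
$$v(\psi_\pm\circ\varphi_t)\pm2ikt\,\psi_\pm(\varphi_tY_*)=0\tag{7.3}$$
*for both signs and all small $t>0$, then $k=0$ and $v=0$.*

*Proof.* First replace $\varphi_t$ by free motion along generic lines $y_j(t)$. The variations $\delta y_j$ are then affine in $t$. The quadratics $|y_j(t)|^2$ have simple and pairwise different zeros, so their square roots are linearly independent over $\mathbb C(t)$. Hence (7.3) holds for each $j$ separately.

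Drop the index $j$, and put $z_\pm=y_1\pm iy_2$ and $\varrho=|y|^2=z_+z_-+y_3^2$. Then
$$2\frac{\delta z_\pm}{z_\pm}-\frac52\frac{\delta\varrho}\varrho\pm2ikt=0 .$$
Letting $t\to\infty$ gives $k=0$. So $\delta z_+/z_+=\delta z_-/z_-$. Since $z_+$ and $z_-$ have different zeros, this ratio is a constant $a$. Therefore
$$2az_+z_-+2y_3\,\delta y_3=\delta\varrho=\tfrac45a\varrho .$$
At a time when $y_3=0$, this gives $a=0$. It follows that $\delta y=0$.

Thus finitely many Taylor coefficients of (7.3) define an injective linear map of $(k,v)$. Injectivity is an open condition. Multiplying the velocities by a large number and rescaling time makes the true outer flow an arbitrarily small analytic perturbation of free motion. It also makes $H_{\rm out}\neq E$. ∎

We fix this $Y_*$.

**Proposition 9.** *On a nonempty open set of real points of $\Sigma$ with $c>0$, the common kernel of $dI$ and of all $d(\mathcal X_I^qJ)$, $q\ge0$, is the tangent space to the rotation orbit.*

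*Proof.* The kernel always contains that tangent space, and rotations act freely. So the condition is open, and it suffices to check it at one point.

For $n=3$, the coordinates on $\Sigma$ are $(c,R)$, and $I=Ec^2+O(c^6)$ with $E\neq0$. So $dI$ alone suffices.

Let $n\ge4$. Suppose the claim fails at $(c_*,\mathrm{Id},Y_*)$ for a sequence $c_*\downarrow0$. Subtracting an infinitesimal rotation, we get nonzero kernel vectors
$$\mathbf v=a\,c\,\partial_c+v,$$
with $v$ tangent to the $Y$-space. Put $k=\mathbf v(hc)/c_*^2$. The equation $\mathbf v(I)=0$ reads
$$c_*^3k+hc_*^2a=O(c_*^6)(|a|+\|v\|).$$
So we may normalise $|k|+\|v\|=1$, and then $a=O(c_*)$.

Let $\Phi_t$ be the flow of $\mathcal X_I$ for the time $-t/c_*^2$, where $0\le t\le t_0$ and $t_0$ is small and fixed. Consider complex initial data with $R=\mathrm{Id}$ and $(\log c,Y)$ within $\rho c_*$ of $(\log c_*,Y_*)$, where $\rho$ is small and fixed.

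Without the error term in (7.1), $c$ is constant and the other coordinates become
$$\big(R_\theta,\ \varphi_{tc^2/c_*^2}(Y)\big),\qquad\theta=-t\,hc/c_*^2 .$$
Here $\operatorname{Im}\theta=O(\rho)$, so the orbit stays in $\mathcal P$. By Gronwall's inequality, the error term changes $\log c$ and $Y$ by $O(c_*^3)$. It therefore changes the frequency $hc/c_*^2$, and hence $R$, by $O(c_*^2)$. By (6.3), uniformly on this set of initial data,
$$c_*^{-6}\,J\circ\Phi_t=(c/c_*)^6\,\psi\big(R_\theta,\varphi_{tc^2/c_*^2}(Y)\big)+O(c_*^2).$$
By Cauchy's estimate, the derivative of the remainder along $\mathbf v$ is $O(c_*)$.

The function $\mathbf v(J\circ\Phi_t)$ is analytic in $t$ and has zero Taylor series, so it vanishes. Since $a=O(c_*)$ and $\mathbf v(\theta)=-kt$, we obtain
$$d_Y\psi\cdot D\varphi_t\,v-kt\,\partial_\theta\psi=O(c_*),$$
evaluated at $(R_\theta,\varphi_tY_*)$ with $\theta=-th(Y_*)/c_*$.

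Pass to a subsequence along which $(k,v)$ converges; the limit is nonzero. Since $h(Y_*)\ne0$, changing $t$ by $O(c_*)$ gives $\theta$ any prescribed value modulo $2\pi$. So in the limit the left side vanishes for all $t\in(0,t_0)$ and all $\theta$, independently. By (7.2), its coefficients of $e^{\mp2i\theta}$ give (7.3). This contradicts Lemma 8. ∎

## 8. Proof of Theorem 1

Let $F$ be a real-meromorphic first integral on $\mathcal M_E$. We work on $Z$, near a real point of the open set in Proposition 9. By Proposition 6, $F$ is invariant under $g_1$ and $g_2$.

**$F$ is holomorphic at most points of $\Sigma$.** Write $F=F_1/F_2$ with coprime holomorphic germs. Then $F_2\circ g_i$ is a unit times $F_2$. Suppose $F_2$ vanished on $\Sigma$. Its lowest-order term in the normal variables would then be a common eigenvector of $\mathsf M_1,\mathsf M_2$, of positive degree, on an open set of real points. This contradicts Lemma 7. After moving the base point slightly, we may assume that $F$ is holomorphic.

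**$F|_\Sigma$ commutes with $I$ and $J$.** The Hamiltonian field $\mathcal X_F$ on $Z$ is invariant under the symplectic map $g_1$. At a point of $\Sigma$ it is therefore fixed by $Dg_1$. Since $\mathsf M_1$ has no eigenvalue $1$, the field $\mathcal X_F$ is tangent to $\Sigma$. Its restriction is then the Hamiltonian field of $f=F|_\Sigma$.

The local flow of $\mathcal X_F$ commutes with $g_1$, so it preserves the normal eigenvalues. Thus $\{f,I\}=\{f,J\}=0$. By the Jacobi identity, $\mathcal X_f$ also annihilates every $\mathcal X_I^qJ$.

**$F|_\Sigma$ is a function of $L$.** By Proposition 9, $\mathcal X_f$ is tangent to the rotation orbits. Equivalently, $df$ is a linear combination of the differentials of the components of $L|_\Sigma$. These are independent, because rotations act freely. So locally $f=\Psi(L)$, with $\Psi$ holomorphic.

**$F$ is a function of $L$.** The germ $F-\Psi(L)$ is invariant under $g_1,g_2$ and vanishes on $\Sigma$. If it were nonzero, its lowest-order normal term would again contradict Lemma 7.

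So $F=\Psi(L)$ on an open subset of $Z$, and hence, by the flow, on an open subset of $\mathcal M_E$. Since $\mathcal M_E$ is connected, $dF\wedge dL\equiv0$. ∎

## Appendix. The moments

Put $\tau_k=\langle s^kP^2\rangle$, $\tau_k'=\langle s^kP'^2\rangle$ and $\tau_k''=\langle s^kP''^2\rangle$. Then $\tau_0=1$ and $\tau_0'=\tau_0''=0$.

The function $f=P^2$ satisfies $(r(rf')')'=4\lambda rf'+2\lambda r'f$; multiply this by $s^k$. Multiply the Legendre equation by $s^{k+1}P'$, and its derivative by $s^{k+1}P''$. Taking residues gives
$$(k+1)\big(k(k+2)-4\lambda\big)\tau_{k+1}+2k(k^2-2\lambda)\tau_{k-1}+k(k-1)(k-2)\tau_{k-3}=0,$$
$$(k-1)\tau'_{k+2}=(k+1)(\lambda\tau_k-\tau'_k),\qquad(k-5)\tau''_{k+2}=(k+1)\big((\lambda-2)\tau'_k-\tau''_k\big).$$
Put $D_1=4\lambda-3$, $D_2=(4\lambda-15)D_1$ and $D_3=(4\lambda-35)D_2$. The values we need are:

| $k$ | $\tau_k$ | $\tau'_k/\lambda$ | $\tau''_k/(\lambda(\lambda-2))$ |
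|---|---|---|---|
| 2 | $-(2\lambda-1)/D_1$ | $-1$ | $0$ |
| 4 | $3(2\lambda^2-8\lambda+3)/D_2$ | $6(\lambda-1)/D_1$ | $1$ |
| 6 | $-5(4\lambda^3-50\lambda^2+138\lambda-45)/D_3$ | $-15(2\lambda^2-10\lambda+9)/D_2$ | $-5(2\lambda-3)/D_1$ |
| 8 | not needed | $140(\lambda^3-14\lambda^2+51\lambda-45)/D_3$ | $70(\lambda-3)^2/D_2$ |

For the vertical mode, $a_3=\frac B2(\tau_6''/\tau_4''+1)$, which is the stated value.

For the planar modes, put $K=3\nu(\nu+1)+\lambda$ and $K_1=4\nu+2$. Then $Q=-KP+K_1sP'+2P''$. Integration by parts gives
$$\langle s^kQ^2\rangle=K\big(K+(k+1)K_1\big)\tau_k-2Kk(k-1)\tau_{k-2}+K_1^2\tau'_{k+2}+\big(4K-2(k+1)K_1\big)\tau'_k+4\tau''_k,$$
$$\langle s^kN^2\rangle=4\nu(\nu+k+1)\tau'_k+4\tau''_{k+2},$$
$$\langle s^kQN\rangle=Kk(\nu+k+1)\tau_{k-1}+\big(K_1(2\nu+k+2)-2K\big)\tau'_{k+1}-2\nu k\,\tau'_{k-1}-4\tau''_{k+1}.$$
In particular $\langle N^2\rangle=0$. The next table lists $\langle f\rangle/(\mu(\mu-1))$.

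| $f$ | $V_1$: $\nu=\mu,\ \lambda=4\nu+2$ | $V_2$: $\nu=-\mu,\ \lambda=2\nu+2$ |
|---|---|---|
| $Q^2$ | $9\nu^2-\nu-2$ | $9\nu^2+\nu-2$ |
| $s^2Q^2$ | $-3(24\nu^3-15\nu^2-41\nu-10)/D_1$ | $-3(12\nu^3+21\nu^2-7\nu-10)/D_1$ |
| $s^4Q^2$ | $(864\nu^4-1632\nu^3-5063\nu^2-2849\nu-770)/D_2$ | $(216\nu^4+408\nu^3-1367\nu^2+881\nu+910)/D_2$ |
| $s^6Q^2$ | $-5(2304\nu^5-10144\nu^4-20824\nu^3+19055\nu^2+61017\nu+27594)/D_3$ | $-5(288\nu^5-136\nu^4-6692\nu^3+17963\nu^2-8025\nu-17766)/D_3$ |
| $s^2N^2$ | $-8(2\nu+1)$ | $-8(\nu+1)$ |
| $s^4N^2$ | $16(2\nu+1)(12\nu-5)/D_1$ | $16(6\nu^2+13\nu+10)/D_1$ |
| $s^6N^2$ | $-40(2\nu+1)(96\nu^2-152\nu+119)/D_2$ | $-40(24\nu^3+44\nu^2+19\nu-91)/D_2$ |
| $sQN$ | $-(5\nu+4)$ | $-(\nu+4)$ |
| $s^3QN$ | $(120\nu^2+101\nu+10)/D_1$ | $(12\nu^2+133\nu+70)/D_1$ |
| $s^5QN$ | $-5(480\nu^3+64\nu^2+709\nu+448)/D_2$ | $-5(24\nu^3+400\nu^2-151\nu-392)/D_2$ |

Substitute these in (3.7) and (3.8), with $(\xi,\eta)=(Q,N)$ on $V_1$ and $(\xi,\eta)=(-N,Q)$ on $V_2$. Dividing by the first row gives $a_1,b_1,a_2,b_2$.

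As a check, all four quantities vanish at $\mu=0$ and at $\mu=1$. At these values the $w$-equation in (3.1) has trivial monodromy for every $(e,S)$.
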